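\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\PD}{\operatorname{PD}}

\begin{document}

\title{Floer simple knots of tunnel number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot in a lens space is Floer simple if its knot Floer homology has the
least possible dimension. Hedden and Rasmussen conjectured that every such
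knot is simple, a statement which implies the Berge conjecture. We prove their
conjecture for knots of tunnel number one, in every lens space and every
homology class. We first show that the dimension of knot Floer homology never
decreases along the sequence of cablings that produces a tunnel. When it
remains constant, the correction terms of the lens space lead to an isotopy
onto a simple knot. We give applications to lens space surgeries.
\end{abstract}

\maketitle

\section*{Introduction}

Knots in lens spaces have been studied intensively because of their role in
Dehn surgery. A lens space $L$ with $|H_1(L)|=p$ has a genus one Heegaard
diagram whose two curves meet in $p$ points, and placing two basepoints in this
diagram describes a \textit{simple} knot. There is one simple knot in each
homology class, and its knot Floer homology has dimension $p$. No knot in $L$
has smaller knot Floer homology, and a knot with $\dim\HFK(L,K)=p$ is called
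\textit{Floer simple.}

M. Hedden \cite{Hedden} and J. Rasmussen \cite{Rasmussen} conjectured that
every Floer simple knot in a lens space is simple (see also \cite{BGH}). By
their work and that of J. Greene \cite{Greene}, this would imply the Berge
conjecture on lens space surgeries. The conjecture is known for
$(1,1)$-knots \cite{Hedden}, and for knots of small genus by a theorem of
K. Baker \cite{Baker,Hedden}. T. Li, Y. Moriah, and T. Pinsky \cite{LMP} proved
the Berge conjecture for knots of tunnel number one, and this settles the case
of tunnel number one knots in $L$ that have a surgery yielding~$S^3$.

Our main result, Theorem~\ref{thm:main}, is that \textit{every Floer simple
knot of tunnel number one in a lens space is simple.} It makes no assumption on
the genus, the homology class, or the surgeries of the knot. Tunnel number one
is a much weaker condition than having a $(1,1)$-position: already in $S^3$,
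such knots have arbitrarily large bridge number with respect to a Heegaard
torus \cite{JT}. Our argument depends on the structure of the disk complex in
genus two, and we do not settle the conjecture for higher tunnel number.

S. Cho and D. McCullough \cite{CMtree} showed that a tunnel is built by a
sequence of rational tangle replacements, called cablings. We review what we
need of this in Section~\ref{sec:cablings}, and collect facts about Floer
homology and simple knots in Sections~\ref{sec:floer} and~\ref{sec:simple}. In
Sections~\ref{sec:arcs} and~\ref{sec:four} we break a cabling into elementary
steps and show that a single Heegaard diagram with four basepoints carries all
of the knots involved in one step. The outcome is the Monotonicity
Theorem~\ref{thm:monotone}. It implies that all of the knots preceding a Floer
simple knot in its cabling sequence are Floer simple.

The second half of the proof follows this sequence forward. In
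Section~\ref{sec:balanced} we show that a step which does not increase the
dimension forces a second difference of correction terms to take at most two
values. In Section~\ref{sec:sliding} we find that this is exactly what is
needed to slide one simple knot across another without creating an
intersection. The induction is completed in Section~\ref{sec:main}, and
Section~\ref{sec:surgery} gives applications to surgery, including surgery on
knots in the Poincar\'e sphere.

Several of our tools have antecedents. Decomposing a cabling into elementary
moves of two points on a torus is a technique of \cite{CMsemi}. The mapping
cones of Section~\ref{sec:arcs} are versions of K. Honda's bypass triangle
(see \cite{EVZ}), and the dimension counts there are modeled on the immersed
curve descriptions of Floer homology in \cite{HRW,Zibrowius}, although we use
neither bordered theory nor immersed curves. Differences of correction terms
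were used to study Floer simple knots in \cite{Rasmussen,NiWu}.

\section{Disks and cablings}
\label{sec:cablings}

Let $Y$ be a rational homology sphere with a genus two Heegaard splitting
$Y=H\cup_\Sigma X$. Disks in $H$ are considered up to isotopy, and a disk and
its boundary are denoted by the same letter. Cutting $H$ along a nonseparating
disk $\tau$ leaves a solid torus, whose core is a knot $K_\tau$. A knot in $Y$
has tunnel number at most one exactly when it is $K_\tau$ for some such
splitting and some~$\tau$.

A \textit{pair} or \textit{triple} is a set of two or three disjoint,
nonisotopic, nonseparating disks in $H$. Every nonseparating disk belongs to a
triple. A triple $\theta=\{\lambda,\tau,\rho\}$ is dual to a $\theta$-curve
which is a spine of $H$, and deleting the edge dual to $\tau$ leaves $K_\tau$.

Fix a pair $\{\lambda,\tau\}$. Cutting $\Sigma$ along it gives a sphere with
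four holes. Each essential nonperipheral curve there bounds a disk in $H$,
called a \textit{slope disk} of the pair. The slope disks are the vertices of a
Farey graph, two being adjacent when their boundaries meet in two points. A
slope disk separates $H$ exactly when it separates the two copies of $\lambda$
from the two copies of $\tau$. So each Farey triangle has exactly one
separating vertex.

\begin{definition}
A \textit{cabling} changes a triple $\theta=\{\lambda,\tau,\rho\}$ to a
different triple $\theta'=\{\lambda,\tau,\rho'\}$. It \textit{retains}
$\lambda$ and $\tau$, \textit{replaces} $\rho$, and \textit{introduces}
$\rho'$. It is \textit{elementary} if $\rho$ and $\rho'$ are adjacent. In that
case the two Farey triangles containing $\rho$ and $\rho'$ have separating third
vertices $\sigma$ and $\sigma'$, which we say \textit{flank} the cabling.
\end{definition}

This is the cabling construction of \cite{CMtree}, except that we allow any of
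the three disks to be replaced. The neighbors of $\rho$ in the Farey graph form
a line along which separating and nonseparating disks alternate. Denote the
separating ones, in order, by $\sigma_k$, $k\in\Z$. The elementary cablings
that replace $\rho$ are then those flanked by $\sigma_k$ and $\sigma_{k+1}$,
one for each~$k$.

\begin{lemma}\label{lem:connected}
Any two triples are joined by a sequence of elementary cablings. If both
contain a given pair, the cablings can be chosen to retain it.
\end{lemma}

\begin{proof}
The neighbors of a separating slope disk form a line of nonseparating ones, so
any path in the Farey graph between nonseparating vertices can be diverted
around the separating vertices. This proves the second statement. The first
follows, since the graph whose vertices are the pairs and triples, with edges
given by inclusion, is a tree \cite{CMtree}, and in particular is connected.
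\end{proof}

\section{Pointed Heegaard diagrams}
\label{sec:floer}

All Floer homology has coefficients in $\Z/2$. Consider a Heegaard diagram for
$Y$, of genus $g$, with $g$ curves of each kind and a finite nonempty set $P$ of
basepoints. Let $\mathcal{H}(P)$ be the homology of the complex whose
differential counts holomorphic disks with multiplicity zero at every point of
$P$. Since $Y$ is a rational homology sphere, admissibility is automatic. We
will use the following standard facts.

\begin{enumerate}
\item[(F1)] Cutting the two handlebodies along the disks of the diagram gives
two balls, and coning $P$ in each of them gives a graph in $Y$. The group
$\mathcal{H}(P)$ is the sutured Floer homology of the exterior of this graph,
with one meridional suture for each edge \cite{Juhasz}. For two points the graph
is a knot $K$ and the group is $\HFK(Y,K)$. For one point the group
is~$\HF(Y)$.

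\item[(F2)] If $P'\subset P$ is nonempty, the multiplicities at the points of
$P-P'$ define a filtration, and hence a spectral sequence from
$\mathcal{H}(P)$ to~$\mathcal{H}(P')$.

\item[(F3)] Each $u\in P$ assigns to a generator $x$ a $\Spinc$ structure
$\s_u(x)$ and a rational Maslov grading $M_u(x)$ \cite{OS,OSabsolute}. If $u$
and $v$ determine the knot $K$, then $\s_u(x)-\s_v(x)=\PD[K]$ for a suitable
orientation of $K$, independent of $x$ \cite[Lemma 2.19]{OS}.

\item[(F4)] Any two generators $x$ and $y$ are connected by a domain $D$ with
rational coefficients, and
\[M_u(x)-M_u(y)=\mu(D)-2n_u(D),\]
where $n_u(D)$ is the multiplicity at $u$ and $\mu(D)$ does not depend on $u$.
This is a theorem of D. Lee and R. Lipshitz \cite{LL}.
\end{enumerate}

For a nonseparating disk $\tau$, a triple $\theta=\{\lambda,\tau,\rho\}$, and a
separating disk $\sigma$, put
\begin{gather*}
n(\tau)=\dim\HFK(Y,K_\tau),\qquad
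N(\theta)=\dim \SFH(X,\lambda\cup\tau\cup\rho),\\
h(\sigma)=\dim \SFH(X,\sigma).
\end{gather*}
These numbers do not depend on the orientation of the sutures \cite{FJR}. For
an elementary cabling $E$ flanked by $\sigma$ and $\sigma'$, put
\[N(E)=h(\sigma)+h(\sigma').\]
A cabling and its reverse have the same value of $N$.

\section{Simple knots and simple triples}
\label{sec:simple}

Let $p\geq 2$ and $q$ be relatively prime, and put
\[\Lambda=\{(i,j)\in\Z^2\;|\;j\equiv qi \bmod p\},\qquad T=\R^2/\Lambda,\qquad
G=\Z^2/\Lambda.\]
The images $A$ and $B$ of the two coordinate axes are circle subgroups of $T$,
and $A\cap B=G\cong\Z/p$. Attach solid tori $V$ and $W$ to $T$ so that $A$
bounds a meridian disk $D_V$ and $B$ bounds a meridian disk $D_W$. The result is
a lens space $L$, and every lens space arises in this way. We take $D_V$ and
$D_W$ to be round, and extend the translations of $T$ to $V$ and $W$ by
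rotations.

The translates $\alpha$ and $\beta$ of $A$ and $B$ by $(\frac12,\frac12)$ form
the \textit{standard diagram} of $L$. Each of its $p$ regions contains one
point of $G$, by which we name it. For $g_1,g_2,g_3\in G$, not necessarily
distinct, choose three distinct basepoints in these regions. The graph of (F1)
is the \textit{simple $\theta$-curve} $\Theta(g_1,g_2,g_3)$. Two basepoints give
in the same way the \textit{simple knot} $K(g_1,g_2)$. When $g_1\neq g_2$, we
can take $K(g_1,g_2)$ to be the union of the chords joining $g_1$ and $g_2$ in
$D_V$ and in $D_W$. Translating all of the $g_i$ by the same element does not
change the isotopy class.

When $Y=L$, we call a triple \textit{simple} if its dual $\theta$-curve is
isotopic to a simple $\theta$-curve. The $p$ generators of the standard diagram
lie in distinct $\Spinc$ structures, so there are no differentials. Thus for a
simple triple $\theta$ and any $\tau\in\theta$, the knot $K_\tau$ is simple and
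\begin{equation}\label{eq:simple}
n(\tau)=N(\theta)=p.
\end{equation}

\begin{lemma}\label{lem:base}
For every genus two splitting $L=H\cup_\Sigma X$, the handlebody $H$ contains a
simple triple.
\end{lemma}

\begin{proof}
By Bonahon and Otal \cite{BO}, $\Sigma$ is isotopic to the stabilization of $T$.
So $H$ is a regular neighborhood of a core of $V$ or $W$ together with a
trivial arc. These cores are $K(0,g)$ with $g=(0,1)$ and $g=(1,0)$, and adding
the trivial arc gives $\Theta(0,0,g)$.
\end{proof}

\section{The complex of an arc}
\label{sec:arcs}

We return to an arbitrary $Y$, and fix a triple $\theta=\{\lambda,\tau,\rho\}$.
Let $Q\subset\Sigma$ be an annular neighborhood of $\rho$. Choose an arc
$\delta$ outside $Q$ which misses $\tau$, crosses $\lambda$ once, and joins a
point $z$ on one boundary circle of $Q$ to a point $w$ on the other. Choose
meridian curves $\alpha_1,\alpha_2$ for $X$ that miss a disk neighborhood $O$
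of~$\delta$.

Let $e_k$, $k\in\Z$, be the spanning arcs of $Q$ from $z$ to $w$, indexed so that
consecutive ones differ by a Dehn twist about $\rho$ and have disjoint
interiors. The boundary of a regular neighborhood of
$\lambda\cup\delta\cup e_k$ is a separating slope curve meeting $\rho$ twice,
and we may index so that it is $\sigma_k$. Write $h_k=h(\sigma_k)$. By a
\textit{loop} we mean an essential arc in $Q$ with both ends at $z$, or both ends
at $w$.

Let $e$ be a spanning arc or a loop. Remove small disks about $z$ and $w$ from
$\Sigma$, attach a band at the two ends of $e$, and use it to close $e$ up to a
circle $\bar e$. The curves $\alpha_1,\alpha_2$ and $\lambda,\bar e$ on the
resulting oriented surface form a sutured Heegaard diagram. Let $C(e)$ be its
chain complex. The differential counts disks in the original surface which have
boundary on $\alpha_1\cup\alpha_2\cup\lambda\cup e$ and do not cover $z$
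or~$w$.

\begin{lemma}\label{lem:arc}
The homology of $C(e_k)$ has dimension $h_k$. If $e$ is a loop, the homology of
$C(e)$ has dimension $N(\theta)$.
\end{lemma}

\begin{proof}
Let $\Sigma_0$ be the complement in $\Sigma$ of a thin neighborhood of $\delta$.
The diagram $(\Sigma_0;\alpha_1,\alpha_2;\emptyset)$ describes $X$, with
$R_+=\Sigma_0$. The surface defining $C(e)$ is $\Sigma_0$ with two bands
attached. They miss the $\alpha_i$, and one is crossed once by $\lambda$ and the
other once by $\bar e$. So the two thickened bands cancel the two corresponding
$2$-handles. The manifold is still $X$, and $R_+$ is now $\Sigma_0$ cut along
$\lambda$ and $e$. The sutures are therefore the boundary of a regular
neighborhood of $\lambda\cup\delta\cup e$. This is $\sigma_k$ if $e=e_k$, and
$\lambda\cup\tau\cup\rho$ if $e$ is a loop. The diagram is admissible since
$H_2(X)=0$.
\end{proof}

The following maneuver will be used repeatedly. Suppose that a curve or arc $e$
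makes a \textit{turn} at $z$. By this we mean that it enters $O$, runs toward $z$,
and doubles back just before reaching it. One side of the turn lies in the same
region as $z$. Place a new basepoint $u$ on the other side, inside the turn. If a
domain $D$ has $n_z(D)=0$, then $n_u(D)$ is plus or minus the multiplicity of
$\partial D$ along $e$ at the turn, the sign depending on whether $u$ lies to the
left or to the right of $e$. The disks with $n_z=n_u=0$ have no boundary at the
turn. They are precisely the disks that are counted when $e$ is cut at the turn
and the two new ends are run into $z$. The same applies to turns at~$w$.

\begin{proposition}\label{prop:growth}
For every $k$,
\[|h_k-h_{k+1}|\leq N(\theta)\leq h_k+h_{k+1}.\]
If $h_0+h_1=N(\theta)$, then $h_{k+1}=h_k+N(\theta)$ for all $k\geq1$, and
$h_{k-1}=h_k+N(\theta)$ for all $k\leq 0$.
\end{proposition}

\begin{proof}
Joining $e_k$ and $e_{k+1}$ by a turn at $z$ or at $w$ produces a loop. Filtering
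its complex by the multiplicity inside the turn exhibits it as the mapping cone
of a map between $C(e_k)$ and $C(e_{k+1})$. By Lemma~\ref{lem:arc}, the induced
map on homology has rank
\[r_k=\tfrac12\big(h_k+h_{k+1}-N(\theta)\big),\]
whichever way it goes. Since $0\leq r_k\leq\min(h_k,h_{k+1})$, the inequalities
follow.

Now draw $e_{k+2}$ as an embedded zigzag with three pieces. The first follows
$e_{k+1}$ from $z$ and turns at $w$, the second follows $e_k$ back and turns at $z$,
and the third follows $e_{k+1}$ to $w$. Let $u$ and $v$ be the points inside the
first and second turns. They lie on opposite sides of the zigzag. Let
$\epsilon_i(x)$ be $1$ if the generator $x$ has a coordinate on the $i$th piece,
and $0$ otherwise. There is then a fixed sign such that every domain $D$ from $x$
to $y$ in $C(e_{k+2})$ satisfies
\[n_u(D)=\pm\big(\epsilon_1(x)-\epsilon_1(y)\big),\qquad
n_v(D)=\pm\big(\epsilon_3(x)-\epsilon_3(y)\big).\]
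Holomorphic disks have nonnegative multiplicities. So none connects the first
piece with the third, and those connecting the middle piece with an outer one
either all start or all end on the middle piece. Thus $C(e_{k+2})$ is the cone of
a map between $C(e_k)$ and $C(e_{k+1})\oplus C(e_{k+1})$. Each of its two
components is a map of the kind considered in the first paragraph, and so has
rank $r_k$ on homology. Consequently
\[h_{k+2}=\begin{cases}2h_{k+1}+h_k&\text{if }r_k=0,\\
2h_{k+1}-h_k&\text{if }r_k=h_k.\end{cases}\]

If $h_0+h_1=N(\theta)$, then $r_0=0$ and $h_2=h_1+N(\theta)$. Whenever
$h_{k+1}=h_k+N(\theta)$ we have $r_k=h_k$, and so
$h_{k+2}=h_{k+1}+N(\theta)$. This proves the statement for $k\geq 1$. The same
argument with the order of the arcs reversed proves it for $k\leq0$.
\end{proof}

\section{The four-pointed diagram}
\label{sec:four}

We keep the notation of Section~\ref{sec:arcs}. Let $E$ be the elementary
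cabling flanked by $\sigma_k$ and $\sigma_{k+1}$, producing
$\theta'=\{\lambda,\tau,\rho'\}$. Join $e_k$ and $e_{k+1}$ by turns at both $z$
and $w$. The result is a closed curve $\gamma$ isotopic to $\rho$, so
$(\Sigma;\alpha_1,\alpha_2;\lambda,\gamma)$ is a Heegaard diagram for $Y$. Let $z'$
and $w'$ be the points inside the turns at $z$ and $w$. Then $z$ and $w'$ lie on
one side of $\gamma$ in $Q$, and $z'$ and $w$ lie on the other. The points
$z',z,w,w'$ lie in this order on an extension of $\delta$ in $O$, which crosses
$\gamma$, $\lambda$, and $\gamma$.

\begin{lemma}\label{lem:four}
The pairs $\{z,w\}$, $\{z',w'\}$, and $\{z,z'\}$ determine the knots $K_\rho$,
$K_{\rho'}$, and $K_\lambda$. Each of $\{z',w\}$ and $\{z,w'\}$ determines
$K_\tau$. Moreover,
\[\dim\mathcal{H}(z,z',w)=\dim\mathcal{H}(z,w,w')=N(\theta),\qquad
\dim\mathcal{H}(z,z',w,w')=N(E).\]
\end{lemma}

\begin{proof}
The points $z$ and $w$ are joined by an arc that meets the curves of the diagram
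only in one point of $\lambda$. So they determine the core of $H$ cut along
$\gamma$, which is $K_\rho$. In the same way $\{z,z'\}$ determines $K_\lambda$.
The knot determined by $\{z',w\}$ or by $\{z,w'\}$ is isotopic to the union of
$\delta$ and a spanning arc of $Q$. This curve misses $\tau$ and meets $\lambda$
once, so it is isotopic to~$K_\tau$.

For $\{z',w'\}$, slide $\gamma$ over $\lambda$ along each of the two halves of
$\delta$. These handleslides avoid $z'$ and $w'$, and afterwards the arc from $z'$
to $w'$ meets only $\lambda$. To identify the new curve, regard the two copies of
$\lambda$ in the four-holed sphere as punctures at $z$ and $w$. The circle
$e_k\cup e_{k+1}$ can be pushed off these punctures in two ways that separate
them. One gives $\gamma$ and the other gives the new curve. Both meet each of
$e_k$ and $e_{k+1}$ once, so they are the two common neighbors of $\sigma_k$ and
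$\sigma_{k+1}$. Hence the new curve is $\rho'$.

Finally, the complexes for the two sets of three basepoints are the complexes
of loops, and the complex for all four is $C(e_k)\oplus C(e_{k+1})$. Now apply
Lemma~\ref{lem:arc}.
\end{proof}

From (F2) we obtain $n(\rho)\leq N(\theta)\leq N(E)$. Applying this also to the
reverse cabling gives
\begin{equation}\label{eq:sandwich}
N(\theta)\leq N(E),\qquad n(\rho')\leq N(\theta')\leq N(E).
\end{equation}

Each generator $x$ has one coordinate on $\gamma$. Let $\epsilon(x)\in\{0,1\}$
record which of the two arcs contains it. For a domain $D$ from $x$ to $y$, the
differences $n_z-n_{z'}$ and $n_{w'}-n_w$ are the multiplicities of $\partial D$ at
the two turns, for a suitable orientation of $\gamma$. These multiplicities
differ by $\pm(\epsilon(x)-\epsilon(y))$. So we can label the arcs in such a way
that
\begin{equation}\label{eq:type}
n_{z'}(D)+n_{w'}(D)-n_z(D)-n_w(D)=\epsilon(x)-\epsilon(y)
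\end{equation}
for all domains $D$, including rational ones. Write
$\mathcal{H}(z,z',w,w')=\mathcal{H}_0\oplus\mathcal{H}_1$ according to
$\epsilon$. The dimensions of the summands are $h_k$ and $h_{k+1}$, in some order.

\begin{proposition}\label{prop:step}
Suppose that either
\begin{enumerate}
\item[(i)] $n(\tau)=N(\theta)$, or
\item[(ii)] $|h_k-h_{k+1}|=N(\theta)$.
\end{enumerate}
Then $n(\rho')=N(\theta')=N(E)$.
\end{proposition}

\begin{proof}
For each of the four basepoints $u$, let $\Phi_u$ be the map on
$\mathcal{H}_0\oplus\mathcal{H}_1$ obtained by counting disks with multiplicity
$1$ at $u$ and $0$ at the other three. By \eqref{eq:type},
\[\Phi_{z'},\Phi_{w'}\colon\mathcal{H}_1\to\mathcal{H}_0,\qquad
\Phi_z,\Phi_w\colon\mathcal{H}_0\to\mathcal{H}_1.\]
A holomorphic disk missing $z$, $z'$, and $w$ has $n_{w'}\leq1$. So the complex
for these three points is a mapping cone, and there is an exact sequence
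\begin{equation}\label{eq:cone}
\mathcal{H}_1\xrightarrow{\;\Phi_{w'}\;}\mathcal{H}_0
\xrightarrow{\;\iota\;}\mathcal{H}(z,z',w)
\xrightarrow{\;\pi\;}\mathcal{H}_1\xrightarrow{\;\Phi_{w'}\;}\mathcal{H}_0.
\end{equation}
Let $d_1$ be the first differential in the spectral sequence from
$\mathcal{H}(z,z',w)$ to $\mathcal{H}(z',w)$. It counts the disks with $n_z=1$
and $n_{z'}=n_w=0$. By \eqref{eq:type}, such a disk goes from $\epsilon=0$ to
$\epsilon=1$ exactly when $n_{w'}=0$. Therefore
\[\Phi_z=\pi\circ d_1\circ\iota.\]

In case (i), Lemma~\ref{lem:four} shows that the two ends of the spectral
sequence have the same dimension, so $d_1=0$. In case (ii), it follows from
\eqref{eq:cone} that $\Phi_{w'}$ is injective or surjective, so $\pi=0$ or
$\iota=0$. In both cases $\Phi_z=0$. Exchanging $z$ with $w$ and $z'$ with $w'$
shows that $\Phi_w=0$.

A holomorphic disk missing $z'$ and $w'$ has $n_z+n_w\leq 1$, again by
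\eqref{eq:type}. So the complex for $\{z',w'\}$ is the cone of a map which
induces $\Phi_z+\Phi_w=0$ on homology. Hence $n(\rho')=N(E)$, and
\eqref{eq:sandwich} completes the proof.
\end{proof}

\section{The Monotonicity Theorem}
\label{sec:monotone}

Call a sequence of elementary cablings \textit{reduced} if none of them is the
reverse of the one before. The conclusion of Proposition~\ref{prop:step}
supplies one of its two hypotheses for the next step of a reduced sequence, and
this gives our first main result.

\begin{theorem}[Monotonicity Theorem]\label{thm:monotone}
Let $E_1,\ldots,E_m$ be a reduced sequence of elementary cablings, where $E_i$
changes $\theta_{i-1}$ to $\theta_i$ and introduces the disk $\tau_i$. Suppose
that $E_1$ retains a disk $\tau_0$ with $n(\tau_0)=N(\theta_0)$. Then
$n(\tau_i)=N(\theta_i)=N(E_i)$ for $1\leq i\leq m$, and
\[n(\tau_0)\leq n(\tau_1)\leq\cdots\leq n(\tau_m).\]
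\end{theorem}

\begin{proof}
For $i=1$ the equalities are Proposition~\ref{prop:step}(i). Assume that they
hold for $i$. If $E_{i+1}$ retains $\tau_i$, then Proposition~\ref{prop:step}(i)
applies again, with $\tau=\tau_i$.

Otherwise $E_{i+1}$ replaces $\tau_i$, and so does the reverse of $E_i$. Index the
separating neighbors of $\tau_i$ so that $E_i$ is flanked by $\sigma_0$ and
$\sigma_1$. Then $h_0+h_1=N(E_i)=N(\theta_i)$. Since the sequence is reduced,
$E_{i+1}$ is flanked by $\sigma_k$ and $\sigma_{k+1}$ with $k\neq0$.
Proposition~\ref{prop:growth} gives $|h_k-h_{k+1}|=N(\theta_i)$, so
Proposition~\ref{prop:step}(ii) applies.

The inequalities now follow from $N(\theta_i)\leq N(E_{i+1})$.
\end{proof}

\begin{example}
Start with the planar $\theta$-curve in $S^3$, for which $N(\theta)=1$. One of
the disks $\sigma_k$, say $\sigma_0$, gives the two-component unlink and has
$h_0=0$. Proposition~\ref{prop:growth} gives $h_k=|k|$. The cabling flanked by
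$\sigma_k$ and $\sigma_{k+1}$ produces the $(2,2k+1)$-torus knot, and its knot
Floer homology does have dimension $|2k+1|$. For the trefoil the flanking values
are $1$ and $2$. Around the trefoil's disk these continue as
$\ldots,7,4,1,2,5,8,\ldots$, and the sums $4+1$ and $2+5$ are the dimensions for
the figure-eight knot and the knot~$5_2$.
\end{example}

\section{Balanced pairs}
\label{sec:balanced}

From now on $Y$ is the lens space $L$. The group $\HF(L,\s)$ is one-dimensional,
and its grading is the correction term $d(\s)$. Using (F3), identify $G$ with
$H^2(L)$ so that $\s_g(x)=\s_0(x)+g$ in the standard diagram. Then
$g=\pm\PD[K(0,g)]$. For $a,b\in G$, define
\[F_{a,b}(\s)=d(\s)+d(\s+a+b)-d(\s+a)-d(\s+b).\]

\begin{definition}
The pair $(a,b)$ is \textit{balanced} if $\max F_{a,b}-\min F_{a,b}\leq2$.
\end{definition}

Since $F_{a,b}=F_{b,a}$ and $F_{-a,b}(\s)=-F_{a,b}(\s-a)$, the difference between
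the maximum and the minimum is unaffected by the order and the signs of $a$
and~$b$.

\begin{lemma}\label{lem:balanced}
Let $\theta=\{\lambda,\tau,\rho\}$ be dual to $\Theta(0,a,b)$, with $\rho$ dual
to the edge through $0$. Let $E$ be an elementary cabling that replaces $\rho$,
and suppose that $N(E)=p$. Then $(a,b)$ is balanced. If $F_{a,b}$ is not
constant, then both disks flanking $E$ have $h>0$.
\end{lemma}

\begin{proof}
Use the four-pointed diagram of $E$. Choose a basis of $\mathcal{H}(z,z',w,w')$
which is homogeneous for $\epsilon$ and for all of the $\s_u$ and $M_u$. For each
of the four points $u$, the spectral sequence to $\mathcal{H}(u)=\HF(L)$
collapses, since both ends have dimension $p$. So as $\xi$ runs through the
basis, $\s_u(\xi)$ runs through all $\Spinc$ structures, and
$M_u(\xi)=d(\s_u(\xi))$.

Put $a'=\s_z-\s_{z'}$ and $b'=\s_w-\s_{z'}$. By Lemma~\ref{lem:four}, these are
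$\pm\PD[K_\lambda]$ and $\pm\PD[K_\tau]$, so they agree with $a$ and $b$ up to
order and signs. The short arcs from $z'$ to $z$ and from $w$ to $w'$ cross
$\gamma$ in the same direction, so $\s_{w'}-\s_w=a'$ as well. Hence
\[F_{a',b'}(\s_{z'}(\xi))=M_{z'}(\xi)+M_{w'}(\xi)-M_z(\xi)-M_w(\xi).\]
By (F4) and \eqref{eq:type}, the right-hand side equals a constant minus
$2\epsilon(\xi)$. So $(a,b)$ is balanced, and if $F_{a,b}$ is not constant then
$\mathcal{H}_0$ and $\mathcal{H}_1$ are both nonzero.
\end{proof}

Next we translate balance into a statement about chords. Assume that $a$ and
$b$ are nonzero, and call $0$, $a$, $b$, and $a+b$ the \textit{special} points.
Let $J_A\subset A$ and $J_B\subset B$ be the arcs that run in the positive
direction from $0$ to $a$. At the nonspecial points of $A$ and of $B$, define
\[\chi_A(u)=1_{J_A}(u)-1_{J_A}(u-b),\qquad
\chi_B(u)=1_{J_B}(u)-1_{J_B}(u-b).\]
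These functions are locally constant, with values in $\{-1,0,1\}$. Observe that
$\chi_A(u)\neq0$ exactly when the chords $[0,a]$ and $[u-b,u]$ of $D_V$ cross. The
same holds for $\chi_B$ and $D_W$.

\begin{lemma}\label{lem:route}
There is an arc $R\subset A$ from $b$ to one of the points $0$ and $a+b$, whose
interior contains no special point, and on whose interior $\chi_A\neq0$.
\end{lemma}

\begin{proof}
In the positive direction along $A$, the function $\chi_A$ jumps up at $0$ and
$a+b$, and down at $a$ and $b$. The sets $\{0,a+b\}$ and $\{a,b\}$ are disjoint, so
no jumps cancel. Thus either $\chi_A=1$ just before $b$, or $\chi_A=-1$ just after
$b$. In the first case the preceding jump must be upward, and in the second case
the following jump must be upward. Let $R$ be the arc from $b$ to that jump.
\end{proof}

\begin{lemma}\label{lem:chords}
Let $a$ and $b$ be nonzero. Then $F_{a,b}$ is not constant. If $(a,b)$ is
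balanced, there is no nonspecial $u\in G$ at which $\chi_A$ and $\chi_B$ are both
nonzero.
\end{lemma}

\begin{proof}
The circles $A$ and $B$ cut $T$ into $p$ squares, whose centers are the generators
of the standard diagram. For a generator $x$, put
\[f(x)=F_{a,b}(\s_0(x))=M_0(x)+M_{a+b}(x)-M_a(x)-M_b(x).\]
Let $y=x+(1,0)$, and let $D$ be a rational domain from $x$ to $y$. Up to an overall
sign, the part of $\partial D$ on $\alpha$ is the unit segment $[x,y]$ plus a
multiple of $\alpha$. The arcs $J_B$ and $J_B+b$ miss $\beta$, so $n_a(D)-n_0(D)$
and $n_{a+b}(D)-n_b(D)$ are their intersection numbers with this part of
$\partial D$. The multiple of $\alpha$ contributes equally to the two. By (F4),
\[f(y)-f(x)=\pm2\chi_B(v),\]
where $v$ is the point at which $[x,y]$ crosses $B$, and the sign is independent
of $x$. In the same way, $f$ changes by $\pm2\chi_A$ across an edge lying in $A$.

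Since $\chi_A$ is not identically zero, $f$ is not constant. Suppose that
$u\in G$ is not special and that $\chi_A(u)$ and $\chi_B(u)$ are nonzero. Among the
four squares around $u$, the two horizontal changes of $f$ are equal, as are the
two vertical changes, and all are $\pm2$. So the values of $f$ on one of the two
diagonal pairs of squares differ by $4$, and $(a,b)$ is not balanced.
\end{proof}

\section{Sliding one simple knot across another}
\label{sec:sliding}

Contracting the edge through $0$ in $\Theta(0,a,b)$ leaves a wedge of the two
knots $K(0,a)$ and $K(0,b)$. We will hold the first knot fixed and rotate the
second, keeping them in contact at one point, until the wedge can be expanded to
a simple $\theta$-curve in a new way.

\begin{proposition}\label{prop:slide}
Let $\{\lambda,\tau,\rho\}$ be dual to $\Theta(0,a,b)$, with $\rho$ dual to the
edge through $0$. Suppose that $a$ and $b$ are nonzero and $(a,b)$ is balanced.
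Then there is a disk $\rho^*\neq\rho$ such that $\{\lambda,\tau,\rho^*\}$ is a
simple triple.
\end{proposition}

\begin{proof}
Let $R$ be the arc of Lemma~\ref{lem:route}. For $u$ in its interior, put
\[\Omega_u=K(0,a)\cup\big(K(0,b)+(u-b)\big),\]
where both knots are unions of chords. Translation by an element of $A$
preserves $D_V$. So $\Omega_u\cap V$ consists of the chords $[0,a]$ and $[u-b,u]$,
which cross once since $\chi_A(u)\neq0$. The two chords in $W$ lie in $D_W$ and
$D_W+u$. If $u\notin G$, these disks are disjoint. If $u\in G$, they coincide, but
then $\chi_B(u)=0$ by Lemma~\ref{lem:chords} and the chords are disjoint. Thus
every $\Omega_u$ is a wedge of two circles, and all of the $\Omega_u$ are ambient
isotopic.

Now let $u$ be close to an end of $R$. Then an endpoint of $[0,a]$ and an endpoint
of $[u-b,u]$ lie close together in one region of the standard diagram. Call them
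the \textit{matched} points. At the end $b$ we match $0$ with $u-b$, at the end $0$
we match $0$ with $u$, and at the end $a+b$ we match $a$ with $u-b$. (If $a+b=0$,
use either of the last two choices.)

Move the crossing chords in $D_V$ to four radii, and move each chord in $W$, within
its own meridian disk, to two radii. The radii of $V$ and of $W$ through the points
of the short arc of $A$ between the matched points sweep out a triangle. Two of its
sides lie in $\Omega_u$, the third is a short arc of the core of $W$, and the
triangle is otherwise disjoint from $\Omega_u$. The union of $\Omega_u$ with the
triangle collapses to $\Omega_u$ from the third side. Collapsing instead from one
of the first two sides leaves a $\theta$-curve which is a cone on three points in
$V$ and in $W$. This is the simple $\theta$-curve
\[\Theta(0,a,b),\qquad\Theta(0,a,-b),\qquad\text{or}\qquad\Theta(a,0,a+b),\]
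according as $u$ is close to $b$, $0$, or $a+b$. In each case the first entry is the
region containing the matched points. This $\theta$-curve and $\Omega_u$ are spines
of the same handlebody, and the disks dual to the second and third edges are the
disks dual to the two circles of~$\Omega_u$.

At the end $b$ we may therefore identify the handlebody with $H$, and these two
disks with $\lambda$ and $\tau$. Carry them along the isotopy. At the other end, the
disk dual to the first edge is a disk $\rho^*$ for which $\{\lambda,\tau,\rho^*\}$
is simple.

To see that $\rho^*\neq\rho$, orient the two circles so that they run through $D_V$
from $0$ to $a$ and from $u-b$ to $u$. At the end $b$ both matched points are initial
points of these chords, so the two circles cross $\rho$ in the same direction. At
the other end one matched point is initial and the other is terminal, so the
circles cross $\rho^*$ in opposite directions.
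\end{proof}

\begin{example}
Take $p=11$, with $G$ labeled so that its points occur along $A$ in the order
$0,1,\ldots,10$ and along $B$ in the order $0,3,6,9,1,4,7,10,2,5,8$. For $a=2$ and
$b=6$, the arc $R$ may be taken to run from $6$ to $8$. Its only interior point in
$G$ is $u=7$. The chords $[0,2]$ and $[1,7]$ cross in $D_V$ but not in $D_W$, and the
slide takes $\Theta(0,2,6)$ to $\Theta(2,0,8)$.
\end{example}

\section{Floer simple knots}
\label{sec:main}

We can now carry out the inductive step.

\begin{proposition}\label{prop:induction}
Let $E$ be an elementary cabling from $\theta=\{\lambda,\tau,\rho\}$ to
$\theta'=\{\lambda,\tau,\rho'\}$. If $\theta$ is simple and $N(E)=p$, then
$\theta'$ is simple.
\end{proposition}

\begin{proof}
After a translation, $\theta$ is dual to $\Theta(0,a,b)$, with $\rho$ dual to the
edge through $0$. By \eqref{eq:simple}, $N(\theta)=p$.
\smallskip

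\noindent\textsl{Case I:} $a=0$ or $b=0$.
\smallskip

The edge dual to $\rho$ is parallel to another edge, say the one dual to
$\lambda$. So $X$ contains a disk $\Delta$ whose boundary meets $\lambda$ and $\rho$
once each and misses $\tau$. The boundary of a regular neighborhood of
$\lambda\cup\partial\Delta$ in $\Sigma$ is a separating neighbor of $\rho$, which we
index as $\sigma_0$. The sutured manifold $(X,\sigma_0)$ is irreducible and is not
taut, since $\Delta$ compresses one side. Hence $h_0=0$
\cite[Proposition 9.18]{Juhasz}. Proposition~\ref{prop:growth} gives first
$h_1=p$, and then $h_k=|k|p$ for all $k$. As $N(E)=p$, the disk $\sigma_0$ flanks
$E$. So $\rho$ and $\rho'$ are consecutive neighbors of~$\sigma_0$.

The disk $\sigma_0$ cuts off from $H$ a solid torus containing $\lambda$, and its
union with a neighborhood of $\Delta$ is a ball. Give this ball a half turn about
an axis through the center of $\sigma_0$, in either direction. This is an isotopy
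of $L$ whose final map preserves $H$, $\lambda$, and $\tau$, and acts on the slope
disks as a half twist about $\sigma_0$. For one of the two directions it takes
$\rho$ to $\rho'$. So the $\theta$-curves dual to $\theta$ and $\theta'$ are
isotopic.
\smallskip

\noindent\textsl{Case II:} $a\neq0$ and $b\neq0$.
\smallskip

By Lemmas~\ref{lem:balanced} and~\ref{lem:chords}, the pair $(a,b)$ is balanced and
both disks flanking $E$ have $h>0$. Proposition~\ref{prop:slide} provides a simple
triple $\theta^*=\{\lambda,\tau,\rho^*\}$ with $\rho^*\neq\rho$. It is enough to show
that $\rho^*=\rho'$.

Suppose not. By Lemma~\ref{lem:connected}, there is a reduced sequence of
elementary cablings from $\theta$ to $\theta^*$ that retain $\{\lambda,\tau\}$. Let
$E'$ be the first of them that is not $E$. It starts at $\theta$ or at $\theta'$, and
it is not the reverse of $E$. We have $N(\theta)=N(E)=p$, and also $N(\theta')=p$ by
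Proposition~\ref{prop:step}(i). So at whichever triple $E'$ starts, we can index the
separating disks so that $E$ is flanked by $\sigma_0$ and $\sigma_1$, and apply
Proposition~\ref{prop:growth}. It gives
\[N(E')\geq p+2\min(h_0,h_1)>p.\]
By Theorem~\ref{thm:monotone}, $N(\theta^*)\geq N(E')>p$. This contradicts
\eqref{eq:simple}.
\end{proof}

Our second main result follows.

\begin{theorem}\label{thm:main}
Let $K$ be a knot of tunnel number at most one in a lens space $L$. If
$\dim\HFK(L,K)=|H_1(L)|$, then $K$ is a simple knot. Moreover, every tunnel of $K$
is represented by an arc whose union with $K$ is isotopic to a simple
$\theta$-curve.
\end{theorem}

\begin{proof}
A tunnel gives a genus two splitting $L=H\cup_\Sigma X$ and a disk $\tau$ in $H$
with $K=K_\tau$. By Lemma~\ref{lem:base}, $H$ contains a simple triple $\theta_0$.
Using Lemma~\ref{lem:connected}, choose a shortest sequence of elementary cablings
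$E_1,\ldots,E_m$ from $\theta_0$ to a triple $\theta_m$ that contains $\tau$. If $m=0$
there is nothing to prove. Otherwise the sequence is reduced and $E_m$ introduces
$\tau$. By \eqref{eq:simple} and Theorem~\ref{thm:monotone},
\[p=N(\theta_0)\leq N(E_1)\leq\cdots\leq N(E_m)=n(\tau)=p.\]
So $N(E_i)=p$ for every $i$, and Proposition~\ref{prop:induction} shows inductively
that $\theta_m$ is simple. Its dual $\theta$-curve is the union of $K$ and an arc
representing the tunnel, and in particular $K$ is simple.
\end{proof}

\section{Lens space surgeries}
\label{sec:surgery}

A knot is \textit{doubly primitive} if it lies on a genus two Heegaard surface and
represents a primitive element of the fundamental group of each handlebody.
J. Berge \cite{Berge} observed that if an integral surgery on $K$ yields a lens
space in which the dual knot is a $(1,1)$-knot, then $K$ is doubly primitive.
Simple knots are $(1,1)$-knots, and a knot has the same tunnel number as its dual.
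So Theorem~\ref{thm:main} applies whenever the dual knot is known to be Floer
simple.

J. Rasmussen and S. Rasmussen \cite{RR} proved that if a rational homology solid
torus has more than one L-space filling, then its L-space filling slopes form an
interval, and the core of the filling is Floer simple for every slope in the
interior of that interval. This gives the following.

\begin{corollary}\label{coro:interior}
Let $K$ be a knot of tunnel number one in a closed orientable $3$-manifold. Suppose
that surgery along a slope $r$ yields a lens space, and that $r$ lies in the
interior of the set of L-space slopes of $K$. Then the dual knot is simple. If $r$
is integral, then $K$ is doubly primitive.
\end{corollary}

For knots in homology spheres, the hypothesis can be expressed in terms of genus.
Suppose that $K$ has genus $g$ and lies in an L-space homology sphere, and that
$\pm p$-surgery on $K$ is an L-space. Then $p\geq2g-1$, and the dual knot is Floer
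simple when $p\geq2g$ \cite{Hedden,Rasmussen}.

\begin{corollary}\label{coro:poincare}
Let $K$ be a knot of tunnel number one and genus $g$ in an L-space homology sphere,
such as the Poincar\'e sphere. If $\pm p$-surgery on $K$ is a lens space and
$p\neq2g-1$, then the dual knot is simple and $K$ is doubly primitive.
\end{corollary}

In $S^3$, a lens space surgery never has $p=2g-1$ \cite{Greene}. So in that case
Corollary~\ref{coro:poincare} recovers the theorem of Li, Moriah, and Pinsky
\cite{LMP} that tunnel number one knots in $S^3$ satisfy the Berge conjecture.

\begin{thebibliography}{99}

\bibitem{Baker} K. Baker, Small genus knots in lens spaces have small bridge
number, \textit{Algebr. Geom. Topol.} 6 (2006).

\bibitem{BGH} K. Baker, J. E. Grigsby, and M. Hedden, Grid diagrams for lens
spaces and combinatorial knot Floer homology, \textit{Int. Math. Res. Not.}
(2008).

\bibitem{Berge} J. Berge, Some knots with surgeries yielding lens spaces,
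arXiv:1802.09722.

\bibitem{BO} F. Bonahon and J.-P. Otal, Scindements de Heegaard des espaces
lenticulaires, \textit{Ann. Sci. \'Ecole Norm. Sup.} (4) 16 (1983).

\bibitem{CMtree} S. Cho and D. McCullough, The tree of knot tunnels,
\textit{Geom. Topol.} 13 (2009).

\bibitem{CMsemi} S. Cho and D. McCullough, Semisimple tunnels, arXiv:1006.5232.

\bibitem{EVZ} J. Etnyre, D. S. Vela-Vick, and R. Zarev, Sutured Floer homology and
invariants of Legendrian and transverse knots, \textit{Geom. Topol.} 21 (2017).

\bibitem{FJR} S. Friedl, A. Juh\'asz, and J. Rasmussen, The decategorification of
sutured Floer homology, \textit{J. Topol.} 4 (2011).

\bibitem{Greene} J. Greene, L-space surgeries, genus bounds, and the cabling
conjecture, \textit{J. Differential Geom.} 100 (2015).

\bibitem{HRW} J. Hanselman, J. Rasmussen, and L. Watson, Bordered Floer homology for
manifolds with torus boundary via immersed curves, arXiv:1604.03466.

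\bibitem{Hedden} M. Hedden, On Floer homology and the Berge conjecture on knots
admitting lens space surgeries, \textit{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{JT} J. Johnson and A. Thompson, On tunnel number one knots that are not
$(1,n)$, \textit{J. Knot Theory Ramifications} 20 (2011).

\bibitem{Juhasz} A. Juh\'asz, Holomorphic discs and sutured manifolds,
\textit{Algebr. Geom. Topol.} 6 (2006).

\bibitem{LL} D. Lee and R. Lipshitz, Covering spaces and $\mathbb{Q}$-gradings on
Heegaard Floer homology, \textit{J. Symplectic Geom.} 6 (2008).

\bibitem{LMP} T. Li, Y. Moriah, and T. Pinsky, Tunnel number one knots satisfy the
Berge conjecture, \textit{Geom. Topol.} 29 (2025).

\bibitem{NiWu} Y. Ni and Z. Wu, Heegaard Floer correction terms and rational genus
bounds, \textit{Adv. Math.} 267 (2014).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, Holomorphic disks and topological
invariants for closed three-manifolds, \textit{Ann. of Math.} (2) 159 (2004).

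\bibitem{OSabsolute} P. Ozsv\'ath and Z. Szab\'o, Absolutely graded Floer homologies
and intersection forms for four-manifolds with boundary, \textit{Adv. Math.} 173
(2003).

\bibitem{Rasmussen} J. Rasmussen, Lens space surgeries and L-space homology spheres,
arXiv:0710.2531.

\bibitem{RR} J. Rasmussen and S. Rasmussen, Floer simple manifolds and L-space
intervals, \textit{Adv. Math.} 322 (2017).

\bibitem{Zibrowius} C. Zibrowius, Peculiar modules for 4-ended tangles,
\textit{J. Topol.} 13 (2020).

\end{thebibliography}

\end{document}
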